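# Exponential volumes of Hitchin moduli spaces in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** For n ≥ 3, the quotient of the PSL(n,ℝ)-Hitchin component of a closed surface by the mapping class group has infinite Goldman volume. Following an idea of Goncharov and Sun, we weight the volume by e^{−W/ħ}, where W is a canonical area. We prove that the weighted volume is finite for every n. We also prove that the volume of {W ≤ t} is asymptotic to c·t^{(n²−1)(g−1)} with c > 0. Finiteness was previously known only for n = 3.

## 1. Introduction

Let S be a closed oriented surface of genus g ≥ 2, with fundamental group Γ and mapping class group Mod. Let H be its PSL(n,ℝ)-Hitchin component. It has dimension 2d, where

$$d=(n^2-1)(g-1),$$

and it carries the Goldman symplectic volume, vol. Integrals over H/Mod are taken in the orbifold sense.

For n = 2, the volume of H/Mod is the Weil–Petersson volume studied by Mirzakhani. Labourie and McShane [LM, p. 284] pointed out that it is infinite for n ≥ 3, and raised the problem of finding a finite replacement. Infiniteness is proved in [CJ], and it holds even for the thick part [AKKLJ].

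### Previous results

The finiteness results I know of all concern n = 3, where H parametrizes convex projective structures.

- Sun [Sun] proved that subsets with bounded projective invariants or bounded area have finite volume. He asked for the top term of the volume as the bound grows.
- Li, Liu, Su and Sun proved polynomial upper bounds for sublevel sets of the Hilbert area, and finiteness of the exponentially weighted volume, for closed and bordered surfaces. I follow the account of their 2026 work in [Cao, §1.1].
- Cao [Cao] computed the volume weighted by the Blaschke area exactly, by equivariant localization.

These works rely on convex projective geometry or on the parametrization by cubic differentials. Both are special to n = 3.

### The potentials

For a ∈ PGL(n,ℝ), let ℓ(a) be the logarithm of the ratio of the largest to the smallest modulus of an eigenvalue. Put ℓ_ρ(γ) = ℓ(ρ(γ)). We use two standard notions of area. Both are positive Mod-invariant Borel functions on H.

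**Liouville volume.** There is a geodesic current μ_ρ with i(μ_ρ,γ) = ℓ_ρ(γ) for all γ [MZ, BCLS]. Set

$$L(\rho)=i(\mu_\rho,\mu_\rho).$$

**Minimal area.** Let 𝕏 be the symmetric space of positive definite n×n matrices of determinant 1. Normalize it by dist(p,q)² = ½ Σ log² e_i, where the e_i are the eigenvalues of p⁻¹q. Then a moves every point by at least ℓ(a).

For X in Teichmüller space, let E(X,ρ) be the infimum of E(f) = ½∫_X |df|² over ρ-equivariant C¹ maps f: X̃ → 𝕏. Set

$$A(\rho)=\inf_X E(X,\rho).$$

This is the least area of an equivariant minimal surface [Lab2].

### New results

**Theorem A.** Let n ≥ 3, g ≥ 2 and W ∈ {L, A}. The quantities

$$V_W(t)=\operatorname{vol}(\{W\le t\}/\mathrm{Mod}),\qquad Z_W(\hbar)=\int_{H/\mathrm{Mod}}e^{-W/\hbar}\,d\mathrm{vol}$$

are finite for all t, ħ > 0. There is a constant c_W = c_W(g,n) ∈ (0,∞) such that

$$V_W(t)\sim c_W\,t^{d}\quad(t\to\infty),\qquad Z_W(\hbar)\sim d!\,c_W\,\hbar^{d}\quad(\hbar\to\infty).$$

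The constant is a tropical volume, given by formula (7). Its positivity comes from the next theorem.

**Theorem B.** Let n ≥ 3. As s → ∞, the measures s^{−2d}(ρ ↦ μ_ρ/s)_* vol converge vaguely to a nonzero, locally finite, Mod-invariant measure m on the space of currents. It is homogeneous of degree 2d, and m-almost every current is filling.

Burger, Iozzi, Parreau and Pozzetti [BIPP] showed that filling currents give a nonempty domain of discontinuity for Mod in the boundary of H. Theorem B says that almost every degeneration is of this kind. For n = 2, none is.

**Corollary C.** Choose ρ at random from {W ≤ t}/Mod with respect to Goldman volume. As t → ∞, both t^{−1/2}·systole(ℓ_ρ) and t^{1/2}·entropy(ℓ_ρ) converge in law to random variables with values in (0,∞).

The last result answers Sun's question for the Hilbert area on closed surfaces.

**Corollary D.** Let n = 3, and let A_Hilb be the Busemann area of the Hilbert metric. Then

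$$\operatorname{vol}(\{A_{\rm Hilb}\le t\}/\mathrm{Mod})\sim c_A\,(8\sqrt3\,t/\pi)^{8g-8}.$$

We treat only closed surfaces, and we do not obtain a closed form for c_W when n ≥ 4.

### Method

Goncharov and Sun [GS] study hyperbolic surfaces with boundary cusps, whose moduli spaces also have infinite volume. They weight the volume by e^{−W} with W an area, control the integral by cutting and unfolding, and obtain a tropical volume in the scaling limit. We apply this scheme to the divergence caused by higher rank.

Their potential is explicit and additive under cutting. We have no such formula, and use a length–area inequality instead. Roughly, a neck of length ℓ can carry a twist of size at most W/ℓ. This bound is integrable, and it scales correctly.

## 2. Quoted tools

Constants C may change from line to line. They never depend on ρ or on the scale parameters R and s.

### Currents

We use the following facts from [Bon] and [Ot].

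- The intersection form i is continuous and bilinear.
- Weighted closed geodesics are dense in the space of currents.
- The space of projective currents is compact.
- A current is determined by its intersections with closed curves.

A current ν is *filling* if i(ν,μ) > 0 for every μ ≠ 0. Filling currents form an open set Fill. If ν is filling, compactness has three consequences:

- the set {μ : i(μ,ν) ≤ 1} is compact;
- every current ν′ satisfies i(·,ν′) ≤ C i(·,ν);
- if ν_m → ν, then i(ν_m,·)/i(ν,·) → 1 uniformly.

The map ρ ↦ μ_ρ is continuous and equivariant. It takes values in Fill, because Hitchin lengths dominate a multiple of hyperbolic length [Lab2].

We also need two deeper results.

**(T1)** [BIPP, Theorem 1.3 and Corollary 1.9; see also EM]. A current that has positive intersection with every simple closed curve is either filling or a measured lamination.

**(T2)** [LiM]. Suppose a locally finite Mod-invariant measure on measured laminations is concentrated on laminations that meet every simple closed curve. Then it is a multiple of Thurston measure, so it is homogeneous of degree 6g−6.

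### Matrices and definability

**(T3)** There is N₀ = N₀(n) with the following property. Any finite set Σ ⊂ PGL(n,ℝ) can be conjugated so that its elements, normalized by |det| = 1, satisfy

$$\log\|a\|\le C+\max\{\ell(w): w\text{ is a product of at most }N_0\text{ elements of }\Sigma\}.$$

This is Bochi's bound on the joint spectral radius [Boc, Theorem B], combined with the Rota–Strang norm and John's ellipsoid theorem.

**(T4)** The real exponential field ℝ_exp is o-minimal [Wil]. In particular, a bounded function of s ≥ 1 that is definable in ℝ_exp has a limit as s → ∞.

### Coordinates

Put k = 3g−3 and r = n−1. A *marking* consists of a pants decomposition α₁,…,α_k and simple closed curves β₁,…,β_k. Each β_j crosses α_j essentially, once or twice, and misses the other α_i. The current η = Σ(α_j+β_j) is filling.

A pants decomposition gives Bonahon–Dreyer coordinates [BD]. After Zhang's linear reparametrization [Zh, Proposition 3.5], they identify H with the cone

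$$\mathcal C=\{y=(\xi,\lambda,\tau)\}=\mathbb R^{(2g-2)(n-1)(n-2)}\times(\mathbb R_{>0}^{r})^k\times(\mathbb R^r)^k .$$

We write ℓ_y, μ_y and W(y) for the objects attached to y. The coordinates have four properties.

**(C1)** The λ_{j,i} are the logarithms of the ratios of consecutive eigenvalues of ρ(α_j). Thus ℓ_j := Σ_i λ_{j,i} equals ℓ_ρ(α_j).

**(C2)** The exponentials of the coordinates are semialgebraic functions on the set Hom_H of Hitchin homomorphisms. Indeed, they are monomials in triple and double ratios of eigenflags of finitely many group elements. The set Hom_H is a union of components of Hom(Γ,PGL(n,ℝ)), so it is closed and semialgebraic.

**(C3)** Twisting along α_j by the positive diagonal centralizer of ρ(α_j) changes only τ_j, and realizes all translations of τ_j. With suitable signs and ordering, the Dehn twist acts by τ_j ↦ τ_j+λ_j.

**(C4)** vol = c₀ dy for a constant c₀ > 0.

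Property (C4) follows from [SWZ, SZ]; see also [BSZ]. Those papers show that the Goldman form has constant coefficients after τ is replaced by a modified invariant τ′. Twists translate τ′ as they translate τ. So τ′−τ depends only on (ξ,λ), and the change has Jacobian one.

### Integration over the quotient

Fix one marking, with current η. For μ ∈ Fill, put

$$N(\mu)=\min_{\phi\in\mathrm{Mod}} i(\phi\mu,\eta),\qquad \theta(\mu)=\Big(2-\frac{i(\mu,\eta)}{N(\mu)}\Big)_+,\qquad \chi(\mu)=\frac{\theta(\mu)}{\sum_\phi\theta(\phi\mu)}.$$

Locally uniformly in μ, only finitely many φ have i(φμ,η) below a given bound. Hence χ is continuous and scale invariant, and Σ_φ χ∘φ = 1. For invariant F,

$$\int_{H/\mathrm{Mod}}F\,d\mathrm{vol}=\int_H F(\rho)\,\chi(\mu_\rho)\,d\mathrm{vol}.$$

This gives an unfolding inequality. If a Borel set B meets every orbit in an invariant set U, then

$$\operatorname{vol}(U/\mathrm{Mod})\le\operatorname{vol}(B).\tag{1}$$

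## 3. Coordinates and lengths

In this section the marking is arbitrary. Let |·| be the ℓ¹ norm, and put

$$\kappa(\lambda)=1-\sum_{j,i}\log(1-e^{-\lambda_{j,i}})\ \ge 1 .$$

This function decreases in each variable and has only logarithmic singularities.

Choose generators for the fundamental group of each pair of pants. Let p(y) be the sum of ℓ_y(w), over all pairs of pants and all words w of length at most N₀ in the generators of that pair of pants.

**Lemma 1.** For all y ∈ 𝒞:

- (a) |y| ≤ C(1+ℓ_y(η));
- (b) ℓ_y(η) ≤ C(|y|+κ(λ));
- (c) |ξ| ≤ C(p(y)+κ(λ));
- (d) |τ_j| ≤ C(ℓ_y(β_j)+|ξ|+|λ|+κ(λ)).

*Proof.* We use a form of the Łojasiewicz inequality. Let f and h ≥ 1 be functions on Hom_H with e^f and e^h semialgebraic. Suppose f is bounded above on each sublevel set of h. Then T ↦ sup{e^f : e^h ≤ T} is finite and semialgebraic, so it grows at most polynomially. Hence f ≤ Ch.

By (C2), it therefore suffices in (a)–(c) to show that the left side is bounded whenever the right side is.

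(a) A bound on ℓ_ρ(η) bounds ℓ_ρ(γ) for each γ, because η is filling. By (T3), ρ can be conjugated into a fixed compact subset of Hom(Γ,PGL(n,ℝ)). Since Hom_H is closed, y stays in a compact subset of 𝒞.

(b) The sublevel sets of |y|+κ(λ) are compact in 𝒞.

(c) View ρ as a flat bundle. Choose a base point in each pair of pants and on each α_j. Join the point on α_j by a path to the base point on each of its two sides. These 2k paths and the pants generators generate the fundamental groupoid.

Suppose p+κ is bounded. By (T3), we can choose frames at the pants base points in which the generators have bounded holonomy. At the point on α_j, choose an ordered eigenframe for the holonomy of α_j.

Transport along each of the 2k paths is then a matrix whose columns are eigenvectors of a boundary holonomy of a pair of pants. These holonomies are bounded. Their eigenvalue gaps are bounded below, because κ is bounded. So after we rescale the columns to unit length, the transport matrices lie in a fixed compact subset of GL(n,ℝ).

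This rescaling amounts to twisting along the α_j and changing the frames there. By (C3), it produces a Hitchin representation with the same ξ. The new representation lies in a fixed compact subset of Hom_H, so ξ is bounded.

(d) Obtain y⁰ from y by setting every τ_i to 0. Obtain y^j by setting τ_i to 0 for i ≠ j. A twist does not change the length of a curve disjoint from the twisting curve. Hence

$$\ell_{y^j}(\eta)\le \ell_y(\beta_j)+\ell_{y^0}(\eta).$$

Apply (a) to y^j and (b) to y⁰. ∎

## 4. Cutting and unfolding

**Lemma 2.** Suppose W(ρ) ≤ R². Then S has a conformal structure and a conformal metric σ of area at most 4R², possibly with cone points, in which every closed curve γ has length at least ℓ_ρ(γ).

*Proof.* For W = A, choose X and f with E(f) < 2R². Multiply the hyperbolic length element by (|df|²+ε)^{1/2}, with ε small.

For W = L, choose a weighted primitive closed geodesic ν = wc so close to 1.2μ_ρ that

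$$i(\mu_\rho,\cdot)\le i(\nu,\cdot)\le\sqrt2\,i(\mu_\rho,\cdot).$$

Then c is filling and i(ν,ν) ≤ 2R². After a small perturbation, c has i(c,c)/2 double points and cuts S into discs.

The dual cell decomposition has one square for each double point. Make each square Euclidean, with side 2w. The total area is 2i(ν,ν) ≤ 4R².

A segment across a square can be replaced by a boundary path at most twice as long. So a closed curve γ of length l is homotopic to an edge loop of length at most 2l. This loop has at most l/w edges, and each edge crosses c once. Therefore l ≥ w·i(c,γ) ≥ ℓ_ρ(γ). ∎

Fix one marking for each of the finitely many Mod-orbits of pants decompositions. Call these the *model markings*.

**Lemma 3.** Suppose W(ρ) ≤ R². After applying a mapping class to ρ, one of the model markings satisfies

$$\ell_\rho(\alpha_j)\,\ell_\rho(\beta_j)\le CR^2\quad\text{for all }j,$$

and ℓ_ρ(γ) ≤ C_γ R for every closed curve γ contained in one of its pairs of pants.

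*Proof.* For each model marking, fix a Riemannian metric in which the α_j are the cores of disjoint flat cylinders of circumference 1 and height 1. For h ∈ [1,∞)^k, let S_h be obtained by stretching the j-th cylinder to height h_j.

Every Riemann surface of genus g is K-quasiconformal to some S_h by a piecewise smooth map, with K = K(g). To see this, take a Bers pants decomposition, whose hyperbolic lengths are at most B(g). Remove the standard collars, each narrowed by a small fixed amount.

The remaining pieces belong to a compact family, parametrized by boundary geodesic lengths in [0,B(g)]³. They therefore admit uniformly bi-Lipschitz maps to the model pieces, with constant speed on the boundary. The collars are conformally flat cylinders whose moduli are bounded below. Affine maps of these cylinders, shearing by less than one turn, complete the map.

Apply this to the surface of Lemma 2, and transport ρ and σ to S_h. Then σ is at most v times the length element of S_h, for a function v with

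$$\int_{S_h}v^2\le 4KR^2.$$

We now average σ-length over families of parallel curves and use Cauchy–Schwarz.

- The horizontal circles of the j-th cylinder give ℓ_ρ(α_j) ≤ CR/√h_j.
- Represent β_j by a curve that crosses the j-th cylinder vertically and avoids the others. A band of fixed width around it has area at most Ch_j. Hence ℓ_ρ(β_j) ≤ CR√h_j.
- A curve γ in a pair of pants has an immersed representative outside the cylinders. An immersed band around it does not depend on h. Hence ℓ_ρ(γ) ≤ C_γ R.

Multiplying the first two bounds finishes the proof. ∎

**Proposition 4.** For R ≥ 1 we have V_W(R²) ≤ CR^{2d}. Moreover, for each ε > 0 there is M such that, for all R ≥ 1,

$$\operatorname{vol}\big(\{W\le R^2,\ N(\mu_\rho)>MR\}/\mathrm{Mod}\big)\le\varepsilon R^{2d}.\tag{2}$$

*Proof.* Suppose W(ρ) ≤ R². By Lemma 3 and Lemma 1(c),(d), some translate of ρ has model coordinates satisfying

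$$\ell_j\le CR,\qquad |\xi|\le C(R+\kappa),\qquad |\tau_j|\le C(R^2/\ell_j+R+\kappa).$$

Write τ_j = a_jλ_j+τ_j^⊥, with τ_j^⊥ orthogonal to λ_j. Dehn twists bring each a_j into [0,1] and change nothing else. Also κ(Rλ) ≤ κ(λ). So the resulting point lies in the dilate R·D of the fixed region

$$D=\{\,\ell_j\le C,\quad |\xi|\le C\kappa(\lambda),\quad 0\le a_j\le1,\quad |\tau_j^\perp|\le C\kappa(\lambda)/\ell_j\ \text{ for all } j\,\}.$$

Integrating over τ_j gives at most Cℓ_j(κ/ℓ_j)^{r−1}. Therefore

$$\operatorname{Leb}(D)\le C\int_{\{\ell_j\le C\}}\kappa(\lambda)^{2d}\prod_j\ell_j^{\,2-r}\,d\lambda .$$

On this domain, ℓ_j^{2−r} ≤ C∏_i λ_{j,i}^{−(r−1)/r}. Each exponent is greater than −1 and κ is logarithmic, so Leb(D) is finite. The first claim now follows from (1) and (C4), summed over the model markings.

Let D_δ be the part of D where every λ_{j,i} ≥ δ. It is compact in 𝒞. By Lemma 1(b), and because the currents of any two markings are comparable, N(μ_y) ≤ C_δR on R·D_δ.

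So for M = C_δ, every orbit in the set in (2) meets R·(D∖D_δ) in one of the model coordinate systems. Since Leb(D∖D_δ) → 0 as δ → 0, inequality (1) gives (2). ∎

## 5. The tropical limit of Goldman volume

*Proof of Theorem B.* Fix y ∈ 𝒞 and a closed curve γ. By (C2), the function s ↦ ℓ_{sy}(γ)/s is definable in ℝ_exp. By Lemma 1(b), it is bounded for s ≥ 1. So it converges, by (T4).

The currents μ_{sy}/s stay in a compact set, and currents are determined by lengths. Hence

$$\mu^y=\lim_{s\to\infty}\mu_{sy}/s$$

exists. It is a Borel function of y. By (C1) and Lemma 1(a),

$$\mu^{ty}=t\mu^y,\qquad i(\mu^y,\alpha_j)=\ell_j>0,\qquad |y|\le C\,i(\mu^y,\eta).\tag{3}$$

Let m be the pushforward of c₀ dy under y ↦ μ^y. By (3), it is nonzero, locally finite and homogeneous of degree 2d.

Let F be a continuous, compactly supported function on currents. Then

$$s^{-2d}\int_H F(\mu_\rho/s)\,d\mathrm{vol}=c_0\int_{\mathcal C}F(\mu_{sy}/s)\,dy\longrightarrow\int F\,dm .$$

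Dominated convergence applies because Lemma 1(a) confines the integrands to a fixed bounded set. The left side is intrinsic. So m is Mod-invariant and does not depend on the pants decomposition.

Every essential simple closed curve α belongs to some pants decomposition. By (3), i(μ,α) > 0 for m-almost every μ. There are countably many α. So by (T1), m-almost every current is filling or a measured lamination.

By (T2), the restriction of m to measured laminations is homogeneous of degree 6g−6. It is also homogeneous of degree 2d, and 2d > 6g−6 because n ≥ 3. Hence this restriction is zero. ∎

The use of (T2) to identify a scaling limit follows Erlandsson and Souto [ES].

By Theorem B, the cone 𝒞° = {y : μ^y is filling} has full Lebesgue measure in 𝒞.

## 6. The tropical limit of the potentials

**Proposition 5.** For y ∈ 𝒞°, the limit W_∞(y) = lim_{s→∞} W(sy)/s² exists and is finite. It satisfies W_∞(ty) = t²W_∞(y).

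Homogeneity is immediate once the limit exists. For W = L, the limit is i(μ^y,μ^y), by continuity of i.

For W = A, we first approximate the energy by definable functions, uniformly in ρ. The averaging argument is adapted from Korevaar and Schoen [KS].

**Lemma 6.** Fix a hyperbolic structure X and ε > 0. There are finitely many weights w_{a,b,γ} ≥ 0, independent of ρ, such that

$$Q(\rho)=\inf_{p_1,\dots,p_l\in\mathbb X}\ \sum_{a,b,\gamma} w_{a,b,\gamma}\operatorname{dist}(p_a,\rho(\gamma)p_b)^2$$

satisfies (1−ε)E(X,ρ) ≤ Q(ρ) ≤ (1+ε)E(X,ρ) for every Hitchin ρ.

*Proof.* Let B_x ⊂ X̃ be the ball of radius t about x. Put ψ(x,z) = (t²−dist(x,z)²)₊, and set

$$I=\int_{B_x}\operatorname{dist}(x,z)^2dz,\qquad J=\int\psi(x,z)\,dz .$$

Both are asymptotic to πt⁴/2 as t → 0. For an equivariant map u: X̃ → 𝕏, define

$$E_t(u)=\frac1I\int_X\int_{B_x}\operatorname{dist}(u(x),u(z))^2\,dz\,dx .$$

Partition a bounded fundamental domain into finitely many Borel cells of diameter at most δ, and translate them by Γ. Let Q(ρ) be the infimum of E_t over equivariant maps that are constant on cells. It has the stated form.

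*Upper bound.* Hitchin representations are irreducible, so there is an equivariant harmonic map f [Cor]. It minimizes energy. Cauchy–Schwarz along geodesics and invariance of Liouville measure give

$$\int_{T^1X}\operatorname{dist}\big(f(x),f(\exp_x av)\big)^2\le a^2\int_{T^1X}|df(v)|^2=2\pi a^2E(f).$$

Integrating against sinh a da over [0,t] yields E_t(f) ≤ E(f).

The target has nonpositive curvature. So the Bochner formula and the mean value inequality give sup|df|² ≤ C_X E(f), with C_X independent of ρ. Let u be obtained by sampling f equivariantly at one point of each cell. Then dist(u,f) ≤ C_X δ√E(f) everywhere. By Minkowski's inequality,

$$Q(\rho)\le E_t(u)\le(1+C_{X,t}\,\delta)^2E(X,\rho).\tag{4}$$

*Lower bound.* Let u be any equivariant map that is constant on cells. Let f(x) be the center of mass of u for the weight ψ(x,z)dz. It is the unique solution of

$$\int\psi(x,z)\log_{f(x)}u(z)\,dz=0,$$

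where log denotes the inverse of the exponential map. The Hessian of ½dist² on 𝕏 is at least the identity. So f is an equivariant C¹ map, and differentiating the equation gives

$$|df(v)|\le\frac2J\,\Big|\int_{B_x}\langle\log_xz,v\rangle\,\big(\log_{f(x)}u(z)-\log_{f(x)}u(x)\big)\,dz\Big| .$$

The subtracted term contributes nothing, because ⟨log_x z,v⟩ has mean zero on B_x.

For an orthonormal basis v₁,v₂, the functions ⟨log_x z,v_i⟩ are orthogonal in L²(B_x), with squared norm I/2. Also log_{f(x)} is 1-Lipschitz, by nonpositive curvature. Bessel's inequality therefore gives

$$|df|^2(x)\le\frac{2I}{J^2}\int_{B_x}\operatorname{dist}(u(x),u(z))^2dz .$$

Integrate over X and take the infimum over u. We obtain

$$E(X,\rho)\le (I/J)^2\,Q(\rho).\tag{5}$$

Choose t small in (5), and then δ small in (4). ∎

*Proof of Proposition 5 for W = A.* By (C2) and the formula for the distance in 𝕏, the function s ↦ Q(sy)/s² is definable in ℝ_exp. By (T3) and Lemma 1(b), some point of 𝕏 is moved a distance O(s) by each generator of Γ. So this function is bounded, and it converges by (T4).

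Since ε in Lemma 6 is arbitrary,

$$e_s(X)=E(X,sy)/s^2$$

converges to a finite limit for every X. A K-quasiconformal change of X changes energy by at most a factor K. So the functions log e_s are equicontinuous, and the convergence is locally uniform on Teichmüller space.

It remains to confine the infimum over X to a compact set. Using |df| as a test metric for extremal length gives

$$\ell_\rho(\gamma)^2\le 2E(X,\rho)\operatorname{Ext}_X(\gamma).\tag{6}$$

Fix X₀. The current μ^y is filling, and √Ext_{X₀} extends to a continuous homogeneous function on measured laminations [Ker]. So there is c > 0 such that

$$\ell_{sy}(\gamma)^2\ge c\,s^2\operatorname{Ext}_{X_0}(\gamma)$$

for all simple γ and all large s. Combining this with (6) and Kerckhoff's formula [Ker],

$$e^{2\operatorname{dist}_{\rm Teich}(X,X_0)}=\sup_\gamma\frac{\operatorname{Ext}_{X_0}(\gamma)}{\operatorname{Ext}_X(\gamma)}\le \frac2c\,e_s(X).$$

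Thus, for large s, the sets {e_s ≤ e_s(X₀)} lie in one compact ball. Uniform convergence on that ball shows that A(sy)/s² = inf_X e_s(X) converges. ∎

## 7. Proofs of the main results

*Proof of Theorem A.* Put

$$f_R(y)=\mathbf 1[W(Ry)\le R^2]\;\chi(\mu_{Ry}),$$

so that R^{−2d}V_W(R²) = c₀∫_𝒞 f_R dy.

The set {W_∞ = 1} meets each ray at most once, so it has measure zero. The function χ is continuous and scale invariant on Fill. Theorem B and Proposition 5 therefore give

$$f_R(y)\to\mathbf 1[W_\infty(y)\le1]\,\chi(\mu^y)\quad\text{for almost every }y.$$

Next we show that no mass escapes. If f_R(y) > 0, then ℓ_{Ry}(η) ≤ 2N(μ_{Ry}). By Lemma 1(a),

$$R|y|\le C\big(1+2N(\mu_{Ry})\big).$$

Given ε, take M from (2). If T is large enough, then for all R ≥ 1 the conditions f_R(y) > 0 and |y| > T force N(μ_{Ry}) > MR. Hence c₀∫_{|y|>T} f_R dy ≤ ε. By Fatou's lemma, the limit function satisfies the same bound.

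On {|y| ≤ T}, bounded convergence applies. We conclude that R^{−2d}V_W(R²) tends to the finite number

$$c_W=c_0\int_{\{W_\infty\le1\}}\chi(\mu^y)\,dy.\tag{7}$$

To see that c_W > 0, use homogeneity:

$$t^dc_W=c_0\int_{\{W_\infty\le t\}}\chi(\mu^y)\,dy\ \longrightarrow\ \int\chi\,dm\qquad(t\to\infty).$$

The measure m is invariant and nonzero, and Σ_φ χ∘φ = 1 holds m-almost everywhere. So ∫χ dm ≠ 0, and therefore c_W ≠ 0.

Finally,

$$Z_W(\hbar)=\int_0^\infty V_W(\hbar v)\,e^{-v}\,dv .$$

Proposition 4 gives V_W(t) ≤ C(1+t)^d, so Z_W(ħ) is finite. Dominated convergence gives ħ^{−d}Z_W(ħ) → d!·c_W. ∎

*Proof of Corollary C.* The argument above still works if we insert a factor F(μ_{Ry}/R), where F is bounded, continuous and invariant on Fill. The integrand in (7) then acquires the factor F(μ^y).

The systole of μ is inf_γ i(μ,γ). Its entropy is the exponential growth rate of #{γ : i(μ,γ) ≤ T}. On Fill, both are invariant, positive and finite. Both are continuous, by uniform convergence of length ratios. They are homogeneous of degrees 1 and −1 respectively. Take F to be any bounded continuous function of these two quantities. ∎

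*Proof of Corollary D.* Let h be the Blaschke metric of a properly convex plane domain, and q its cubic differential. Normalize them so that the curvature is K = −1+|q|². By Calabi's theorem, K ≤ 0. Write A_Bl for the Blaschke area of the quotient surface.

For n = 3, the equivariant minimal surface is unique and comes from the affine sphere [Lab1]. In our normalization its induced metric is 2(2+|q|²)h = 2(3+K)h. By Gauss–Bonnet,

$$A=6A_{\rm Bl}-8\pi(g-1).$$

Let b be the ratio of the Busemann area density to the Blaschke area density. Both b and K are continuous, projectively invariant functions of the pointed domain [BH, §3]. By Benzécri's theorem, the projective group acts cocompactly on pointed domains.

Suppose K vanishes at a point. The strong maximum principle, applied to Δ log|q|² = 6(|q|²−1), gives K ≡ 0. The domain is then a triangle.

Parametrize the triangle by [e^{v₁}:e^{v₂}:e^{v₃}] with Σv_i = 0. There h = ⅓Σdv_i². The Hilbert unit ball is the hexagon {|v_i−v_j| ≤ 2}, of Euclidean area 4√3. Hence b equals b₀ = √3π/4.

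By compactness, |b−b₀| ≤ ε+C_ε|K| on every domain. Integrating and using Gauss–Bonnet gives

$$|A_{\rm Hilb}-b_0A_{\rm Bl}|\le\varepsilon A_{\rm Bl}+4\pi(g-1)C_\varepsilon .$$

So A/A_Hilb → 6/b₀ = 8√3/π, uniformly as A → ∞. Theorem A completes the proof. ∎

**Remark.** For n = 3, the constant can be evaluated using [Cao, Corollary 1.3], with the Goldman form defined by the trace pairing. Let 𝔼₃ be the bundle of cubic differentials over the moduli space of stable curves. The top term in Corollary D is then

$$\frac{(64/3)^{4g-4}}{(8g-8)!}\Big(\int_{\overline{\mathcal M}_g}c(\mathbb E_3^\vee)^{-1}\Big)\,t^{8g-8}.$$

None of the proofs above depends on [Cao].
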